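# On geometric representations of $G_{\mathbb Q}$ with monodromy group $E_6$ or $\mathrm{GL}_n$

Claude

*Autonomous unpublished manuscript*

*Résumé.* Nous construisons, dans la cohomologie de surfaces définies sur $\mathbb Q$, des représentations $\ell$-adiques de $G_{\mathbb Q}$ dont l'image est Zariski-dense dans $E_6$, ou dans $\mathrm{GL}_n$ pour $n\ge4$.

*Summary.* We construct, in the cohomology of surfaces over $\mathbb Q$, $\ell$-adic representations of $G_{\mathbb Q}$ with Zariski dense image in $E_6$, or in $\mathrm{GL}_n$ for any $n\ge 4$. For large $p$, it follows that $E_6(p)$ if $p\equiv1 \bmod 3$, and ${}^2E_6(p)$ if $p\equiv 2\bmod 3$, is a regular Galois group over $\mathbb Q$.

## 1. Introduction and statement of the main result.

We write $G_{\mathbb Q}$ for the absolute Galois group of $\mathbb Q$. Let $\omega$ be a primitive cube root of unity and $E=\mathbb Q(\omega)$. The letter $\lambda$ denotes a finite place of $E$, and $\ell$ its residue characteristic.

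An $\ell$-adic representation of $G_{\mathbb Q}$ is *geometric* if it is unramified at almost all primes and de Rham at $\ell$. Tate twists of subquotients of the cohomology of smooth projective varieties are geometric. The *monodromy group* of a representation is the Zariski closure of its image, taken over $\overline{\mathbb Q}_\ell$. By $E_6$ we mean the simply connected group of this type, embedded in $\mathrm{GL}_{27}$ by a minuscule representation.

Serre asked whether exceptional groups such as $G_2$ and $E_8$ arise from motives ([19], 8.8). Over $\mathbb Q$, the monodromy group $G_2$ was obtained by Dettweiler and Reiter [6], and $E_7$ and $E_8$ by Yun [23]. Patrikis constructed geometric representations of all exceptional types by deformation [18]. In type $E_6$, however, his representations of $G_{\mathbb Q}$ have a disconnected monodromy group containing an outer automorphism. Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis obtained motivic compatible systems with monodromy group $E_6$ over CM fields [2].

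These deformation arguments require complex conjugation to act on the Lie algebra as a Chevalley involution. That involution is outer in type $E_6$ and in type $A_n$ for $n\geq2$. Tang has realized these groups as monodromy groups of $G_{\mathbb Q}$, without asserting that the representations are geometric [21]. To our knowledge, no geometric representation of $G_{\mathbb Q}$ with monodromy group $E_6$ was known.

Krämer discovered that $E_6$ is the Tannaka group of the surface of lines on a cubic threefold [13]. Forey, Fresán and Kowalski studied the corresponding character sums over finite fields [7]. The work closest to ours is that of Krämer, Litt and Maculan [14]. They find local systems with monodromy $E_6$ in the cohomology of abelian covers of these surfaces, on level covers of the moduli space of cubic threefolds. We use the same cohomology groups. What we add is a cover of degree $3$ defined over $\mathbb Q$ on a rational family, and the computation of the monodromy of that family.

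If $\mathbb Z/3$ acts on a vector space $H$ over an extension of $E$, let $H_\omega$ be the subspace on which the generator acts by $\omega$. We prove:

**Theorem 1.** *There exist a dense open subset $U\subset\mathbb A^{16}_{\mathbb Q}$, a family $Y\to U$ of smooth projective surfaces with a free action of $\mathbb Z/3$, and a character $\nu:G_{\mathbb Q}\to\{\pm1\}$ with the following properties. For $f\in U(\mathbb Q)$, put*
$$\rho_{f,\lambda}=H^2(Y_{f,\overline{\mathbb Q}},E_\lambda)_\omega(1)\otimes\nu .$$

- *For each $f$, the $\rho_{f,\lambda}$ form a compatible system of geometric representations of $G_{\mathbb Q}$ of dimension $27$. Their Hodge–Tate weights are $-1,0,1$, with multiplicities $6,15,6$.*
- *For each $\lambda$, and every $f$ outside a thin subset of $U(\mathbb Q)$, the monodromy group of $\rho_{f,\lambda}$ is $E_6$.*

*Remark.* The thin set depends on $\lambda$. One $f$ can be chosen for any finite set of places. We do not prove that one $f$ serves for all of them.

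The family, defined in 2.1, comes from cubic threefolds containing two triple lines conjugate over $E$. In 2.2 we show that its geometric monodromy group is connected. The main step is 2.3, where a character sum gives irreducibility, by the method of moments of Katz [11]. This leaves $\mathrm{SL}_{27}$ and $E_6$, and Krämer's theorem excludes the former. Section 3 gives an application to the inverse Galois problem. Section 4 treats $\mathrm{GL}_n$.

## 2. Proof of Theorem 1.

### 2.1. A family of surfaces over $\mathbb Q$.

#### 2.1.1. Lines on a cubic threefold.

Let $X\subset \mathbb P^4$ be a cubic threefold over $\mathbb C$, and let $F$ be its scheme of lines. We use the following classical facts ([3], §§7–10).

- If $X$ is smooth, $F$ is a smooth connected surface with topological Euler characteristic $27$ and $\chi(\mathcal O_F)=6$. The lines meeting a given line $d\subset X$ form a curve, which supports the incidence divisor $C_d$. The divisors $C_d$ are algebraically equivalent to one another.
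- Suppose that the only singularity of $X$ is one ordinary double point. The lines through it form a smooth canonical curve $C\subset\mathbb P^3$ of genus $4$. The surface $F$ is integral, smooth outside $C$, and has two smooth transverse branches along $C$. Projection from the double point sends a general line of $X$ to a general secant of $C$.

#### 2.1.2. The family.

Consider the $\mathbb Q$-vector space $\mathbb Q\oplus E^2$ and its projective space $\mathbb P^4$. Over $E$ it has coordinates $x$, $u=(u_1,u_2)$ and $v=(v_1,v_2)$, where $v_i$ is the conjugate of $u_i$. The monomials
$$xu_iv_j,\qquad u_iu_jv_k,\qquad u_iv_jv_k$$
span a space of dimension $4+6+6=16$ which is stable under conjugation. It descends to a $\mathbb Q$-vector space $W$ of cubic forms.

Let $T=x^3+W\simeq\mathbb A^{16}_{\mathbb Q}$. For $f\in T$, let $X_f$ be the cubic $f=0$. Let $U\subset T$ be the open set where $X_f$ is smooth. The planes $P=\{v=0\}$ and $P'=\{u=0\}$ cut out on $X_f$ the cycles $3d$ and $3d'$, where
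$$d=\{x=v=0\},\qquad d'=\{x=u=0\}.$$

**Lemma 1.** *The set $U$ is not empty. If $f$ is a general point of an irreducible component of the hypersurface $(T\setminus U)_{\mathbb C}$, the only singularity of $X_f$ is one ordinary double point.*

*Proof.* Put $\Omega=\mathbb P^4\setminus(P\cup P')$. The space $W_{\mathbb C}$ contains the products of the $u_iv_j$ with all linear forms. Hence the linear system $\mathbb Cx^3+W_{\mathbb C}$ embeds $\Omega$.

Write the part of $f$ of bidegree $(2,1)$ in $(u,v)$ as $q_1(u)v_1+q_2(u)v_2$. The singular points of $X_f$ on $d$ are the common zeros of $q_1$ and $q_2$. They exist exactly on the irreducible hypersurface $\Delta\subset T_{\mathbb C}$ defined by the resultant. Define $\Delta'$ in the same way for $d'$. By Bertini's theorem on $\Omega$, the set $U$ is not empty.

Let $f$ be general in $\Delta$. After a change of the variables $u$, the common zero is $u=(1,0)$. The linear system so defined has no base point on $\Omega$, because it contains the $u_iv_jv_k$. So $X_f$ has no other singular point. The tangent cone is
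$$x\,b(v)+u_2\,c(v)+q(v),$$
with $b,c$ general linear forms and $q$ a quadratic form. It is nondegenerate, since $b$ and $c$ are independent. The same argument applies to $\Delta'$.

Any other component is a dense open subset of the dual variety of the closure of $\Omega$. Its general member is smooth along $d\cup d'$. By biduality in characteristic $0$, it has exactly one singular point on $\Omega$, and this point is an ordinary double point. $\square$

#### 2.1.3. The cover.

Let $\pi:F\to U$ be the family of surfaces of lines. Consider the Plücker coordinates $u_1\wedge u_2$ and $v_1\wedge v_2$. They vanish on the lines meeting $P'$ and $P$ respectively. Let $F^\circ\subset F$ be the open set where both are nonzero, and put $Z=F\setminus F^\circ$. The fibres of $Z\to U$ are curves. Put
$$h=\frac{v_1\wedge v_2}{u_1\wedge u_2}.$$

Let $S$ be the norm one torus of $E/\mathbb Q$. The conjugate of $h$ is $h^{-1}$, so $h$ defines a morphism $F^\circ\to S$ over $\mathbb Q$. The kernel of the isogeny $s\mapsto s^3$ of $S$ is generated by the rational point $\omega\in S(\mathbb Q)$. Therefore the equation $s^3=h$ defines a torsor over $F^\circ$ under the *constant* group $\mathbb Z/3$. Descents to $\mathbb Q$ of this kind are used in [22] and [12].

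On a geometric fibre $F_f$, the divisor of $v_1\wedge v_2$ is the image of the cycle $P\cdot X_f=3d$ under the incidence correspondence. The same holds for $u_1\wedge u_2$ and $3d'$. Thus
$$\operatorname{div}(h)=3(C_d-C_{d'}).$$
By purity, the torsor extends to an étale $\mathbb Z/3$-torsor $Y\to F$. Since $C_d-C_{d'}$ is algebraically trivial, $Y_f\to F_f$ is geometrically the pull-back of a torsor over the Albanese variety of $F_f$.

Let $L$ be the $\omega$-part of the direct image on $F$ of the constant sheaf of $Y$. It is a local system of rank one. Put
$$V=R^2\pi_*L .$$
We use this notation both with complex coefficients on $U(\mathbb C)$ and with coefficients in $E_\lambda$ on $U$. Let $G$ be the Zariski closure of the image of $\pi_1(U(\mathbb C))$ acting on a fibre of $V$. It is reductive by Deligne's semisimplicity theorem ([4], 4.2.6).

### 2.2. Local monodromy.

**Proposition 1.** *The group $G$ is connected and semisimple. As an algebraic group, it is generated by unipotent elements whose fixed spaces have codimension at most $8$. It contains the homothety $\omega$.*

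*Proof.* As $T(\mathbb C)$ is simply connected, $\pi_1(U(\mathbb C))$ is generated by conjugates of small loops around general points of the components of $T\setminus U$. Let $f_0$ be such a point. By Lemma 1, the surface $F_0$ of lines on $X_{f_0}$ has a double curve $C$ as in 2.1.1.

We first describe the degeneration at a point of $C$. In the space of all cubics, the discriminant hypersurface $\delta=0$ is smooth at $f_0$. The variety of pairs consisting of a cubic form and a line on it is smooth, being a vector bundle over the Grassmannian. By the Morse lemma with parameters, it has a local equation $yz=\varphi(w,f)$, where $w$ is a coordinate along $C$.

If $f$ is close to $f_0$ and $\delta(f)=0$, the surface of lines is singular along a curve close to $C$. Hence $\varphi(\cdot,f)=0$. So $\delta$ divides $\varphi$, and the quotient is a unit because the total space is smooth. Over a small disc in $T$ through $f_0$, with coordinate $t$ and transverse to the component, the local equation is therefore $yz=t^k$ for some $k\geq1$.

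Next, $h$ is a unit at the general point of $F_0$. Indeed, projection from the double point sends each of $d,d'$ to a point or a line. A general secant of the nonplanar curve $C$ meets neither. So $L$ has trivial monodromy around the irreducible surface $F_0$, and extends across its smooth points.

At a point of $C$, the part $t\ne0$ of a small neighbourhood has the homotopy type of a product of two circles. One is the Milnor fibre. The other is a loop around a branch of $F_0$ which projects with degree one to the punctured disc. The local system $L$ is trivial on the second circle.

It follows that the monodromy acts trivially on the sheaves of nearby cycles $R^i\Psi L$, and hence unipotently on $V$. Moreover, $R^1\Psi L$ is a local system of rank at most one on $C$, and $R^i\Psi L=0$ for $i>1$. We obtain an equivariant exact sequence
$$H^2(F_0,R^0\Psi L)\longrightarrow V_t\longrightarrow H^1(C,R^1\Psi L).$$
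The monodromy is trivial on the first term. The last term has dimension at most $8$, since $C$ has genus $4$. This proves the assertion about generators. A reductive group generated by unipotent elements is connected and semisimple.

Finally, let $r\in\mathbb C^*$ act by $(x,u,v)\mapsto(x,u,rv)$. This action preserves $T_{\mathbb C}$ and $U_{\mathbb C}$, and multiplies $h$ by $r^2$. The pull-back of $F$ by an orbit map $\mathbb C^*\to U(\mathbb C)$ is the constant family $\mathbb C^*\times F_f$. On it, $L$ is the external product of $L|_{F_f}$ with a local system of order $3$ on $\mathbb C^*$. The loop $|r|=1$ therefore acts on $V$ by $\omega^{\pm1}$. $\square$

**Corollary 1.** *The local system $V$ on $U(\mathbb C)$ has no nonzero subquotient with finite monodromy.*

Indeed, the connected group $G$ would act trivially on such a subquotient, whereas $G$ contains $\omega$.

### 2.3. Irreducibility.

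#### 2.3.1. A character sum.

Let $\mathbb F_q$ be a finite field of characteristic greater than $3$, with a homomorphism $\mathbb Z[\omega]\to\mathbb F_q$. We use the coordinates $x,u,v$ over $\mathbb F_q$. Let $\chi$ be a character of $\mathbb F_q^*$ of order $3$. For $f\in T(\mathbb F_q)$, put
$$\sigma(f)=\sum_m\chi(h(m)),$$
where $m$ runs over the $\mathbb F_q$-lines of $X_f$ which meet neither $P$ nor $P'$.

**Lemma 2.** *We have $\sum_{f\in T(\mathbb F_q)}|\sigma(f)|^2\le q^{18}$.*

*Proof.* Let $M$ be the space of linear forms in $u$. A line of $\mathbb P^4$ which meets neither $P$ nor $P'$ has a unique parametrization
$$u\longmapsto(a(u),u,gu),\qquad a\in M,\quad g\in\mathrm{GL}_2(\mathbb F_q).$$
On this line, $h=\det g$. Let $f_{a,g}(u)=f(a(u),u,gu)$.

Identify the linear forms on $\mathrm{Sym}^3M$ with the symmetric trilinear forms $\xi$ on $M$. If $\psi$ is a nontrivial additive character, then
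$$\sigma(f)=q^{-4}\sum_{a,g,\xi}\chi(\det g)\,\psi(\xi(f_{a,g})).$$

Call $\xi$ *degenerate* if $\xi(m,\cdot,\cdot)=0$ for some nonzero $m\in M$. Such a form is a multiple, possibly zero, of evaluation at a nonzero vector $e\in\mathbb F_q^2$. In that case $\xi(f_{a,g})$ depends on $g$ only through $ge$. The sum of $\chi(\det g)$ over the $g$ with a given value of $ge$ is zero. So we may omit the degenerate $\xi$.

Write $f=x^3+f'$ with $f'\in W$. Then
$$\xi(f_{a,g})=\xi(a,a,a)+\mu_{a,g,\xi}(f'),$$
where $\mu_{a,g,\xi}$ is a linear form on $W$. We claim that, for nondegenerate $\xi$, this linear form determines $(a,g,\xi)$.

The form $\mu_{a,g,\xi}$ determines the values
$$\xi(m_1,m_2,g^*n_1),\qquad \xi(m_1,g^*n_1,g^*n_2),\qquad \xi(a,m_1,g^*n_1),$$
for $m_i\in M$ and linear forms $n_i$ in $v$. Suppose that $(a',g',\xi')$ gives the same values, and put $k=g^*(g'^*)^{-1}\in \mathrm{GL}(M)$. The first two sets of values give
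$$\xi(m_1,m_2,km_3)=\xi'(m_1,m_2,m_3)=\xi(m_1,km_2,km_3).$$
Hence $\xi(m_1,(k-1)m_2,km_3)=0$ for all $m_1,m_2,m_3$. As $\xi$ is nondegenerate, $k=1$. So $g=g'$ and $\xi=\xi'$. The third set of values then gives $\xi(a-a',\cdot,\cdot)=0$, whence $a=a'$. This proves the claim.

Thus $q^4\sigma$ is a linear combination of at most $q^2q^4q^4=q^{10}$ distinct additive characters of $W(\mathbb F_q)$, with coefficients of absolute value $1$. By orthogonality,
$$\sum_f|\sigma(f)|^2\le q^{-8}q^{16}q^{10}=q^{18}.\qquad\square$$

#### 2.3.2. The local system $V$.

**Proposition 2.** *We have $R^i\pi_*L=0$ for $i\ne2$. The local system $V$ has rank $27$, and $G$ acts irreducibly on it.*

*Proof.* For geometrically semisimple lisse sheaves $\mathcal V_1,\mathcal V_2$, let $\langle \mathcal V_1,\mathcal V_2\rangle$ be the dimension of the space of geometric homomorphisms between them. Extend this pairing bilinearly.

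We use the following consequence of the trace formula and of [5]. Let $B/\mathbb F_q$ be smooth and geometrically connected of dimension $b$. Let $\mathcal V_1,\mathcal V_2$ be lisse on $B$ and pure of weight $w$, with trace functions $t_1,t_2$. Then
$$\limsup_{n\to\infty}\ q^{-n(b+w)}\sum_{f\in B(\mathbb F_{q^n})}|t_1(f)-t_2(f)|^2\ \ge\ \langle \mathcal V_1-\mathcal V_2,\mathcal V_1-\mathcal V_2\rangle. \tag{1}$$
Indeed, up to $O(q^{-n/2})$, the normalized sum is a signed sum of $n$-th powers of numbers of absolute value $1$. They are the normalized eigenvalues of Frobenius on the groups $H^{2b}_c(\mathcal V_i\otimes \mathcal V_j^\vee)$. It suffices to choose $n$ so that all these powers are close to $1$.

Put $A=R^2(\pi|_Z)_*L$. Its fibres are summands of the $H^2$ of the inverse images of the curves $Z_f$ in $Y_f$. So, on a dense open set, $A$ is lisse, pure of weight $2$, and has finite geometric monodromy. By Corollary 1, $\langle V,A\rangle=0$.

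Spread out over a dense open subscheme $U'$ of $T$ over $\mathbb Z[\omega,1/N]$, with $6\ell\mid N$. We may assume that $F\to U'$ is smooth and projective and that $Z\to U'$ has fibres of dimension one. We may also assume that all the sheaves $R^i\pi_*L$ and $R^i(\pi|_Z)_*L$ are lisse.

The pairings between $V$ and $A$ are dimensions of top cohomology groups with compact support. By constructibility, they have the same values in characteristic $0$ and on almost all closed fibres of $U'$. Choose such a fibre, not empty.

For a point $f$ of this fibre with values in $\mathbb F_q$, the trace formula gives, for the appropriate $\chi$,
$$\sigma(f)=\sum_i(-1)^i\operatorname{tr}(\mathrm{Frob}_f\mid R^i\pi_*L)-\operatorname{tr}(\mathrm{Frob}_f\mid A)+O(q^{1/2}).$$
The error is uniform in $f$ and $q$, and $R^i\pi_*L$ is pure of weight $i$. Lemma 2 and (1), applied first with $w=4$ and then with $w=3$, show that $R^4\pi_*L=R^3\pi_*L=0$. The same holds for $L^{-1}$. Poincaré duality then gives $R^0\pi_*L=R^1\pi_*L=0$. The rank of $V$ is therefore the Euler characteristic of $F_f$, which is $27$.

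Now apply Lemma 2 and (1) with $w=2$. We obtain
$$\langle V,V\rangle+\langle A,A\rangle=\langle V-A,V-A\rangle\le1 .$$
Since $V\ne0$, it is geometrically irreducible. $\square$

### 2.4. Krämer's theorem.

#### 2.4.1. Statement.

Let $F_f$ be the surface of lines on a smooth complex cubic threefold, embedded in its Albanese variety $J_f$. Under convolution, the perverse sheaf $\delta=\mathbb C_{F_f}[2]$ generates a Tannakian category, modulo objects of Euler characteristic zero [15]. In this category, the simple objects of dimension one are the skyscraper sheaves of rank one.

**Theorem 2** (Krämer [13]). *After a suitable translation of $F_f$ in $J_f$, the Tannaka group of $\delta$ is $E_6$, and $\delta$ corresponds to an irreducible representation of dimension $27$.*

The third tensor power of that representation has exactly one constituent of dimension one. Let $m:F_f^3\to J_f$ be the sum map. It follows that
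$$Rm_*\mathbb C[6]=\delta*\delta*\delta$$
has exactly one simple summand with finite support, counted with multiplicity. This is the only consequence we need. It does not depend on the translation.

#### 2.4.2. Complement.

**Proposition 3.** *The group $G$ stabilizes a line in $V^{\otimes3}$.*

*Proof.* We work over $\mathbb C$. Let $J\to U$ be the relative Albanese variety. Embed $F$ in $J$ by sending the section $d$ to zero.

By 2.1.3, $L|_{F_f}$ comes from a unique character of $H_1(J_f,\mathbb Z)$. This character is invariant under $\pi_1(U)$. It therefore defines a local system $L_J$ on $J$ which is trivial on the zero section. The restriction of $L_J$ to $F$ differs from $L$ by a local system of rank one pulled back from $U$.

Let $m:F\times_UF\times_UF\to J$ be the sum map. By the Künneth formula and Proposition 2, the direct image on $U$ of $Rm_*\mathbb C[6]\otimes L_J$ is a twist of $V^{\otimes3}$ by a local system of rank one.

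By the decomposition theorem [1], $Rm_*\mathbb C$ is a sum of shifted simple perverse sheaves. Let $K$ be the sum of those whose support is generically finite and dominant over $U$. On a general fibre $J_f$, it restricts to the sum of the summands with finite support. By 2.4.1, this is a shifted skyscraper sheaf of rank one.

The direct image of $K\otimes L_J$ thus gives a summand of rank one of $V^{\otimes3}$ over a dense Zariski open subset of $U$. Restriction to this subset does not change $G$. $\square$

### 2.5. Conclusion of the proof of Theorem 1.

**Lemma 3.** *We have $G=E_6$.*

*Proof.* By Propositions 1 and 2, $G$ is a connected semisimple irreducible subgroup of $\mathrm{GL}_{27}$.

Suppose that $G$ is not almost simple. Then the representation is a tensor product $V_1\otimes V_2$ of irreducible representations of dimensions $3$ and $9$ of the simply connected cover of $G$. One of the generators of Proposition 1 has the form $\gamma_1\otimes \gamma_2$, with $\gamma_1,\gamma_2$ unipotent and $\gamma_1\ne1$.

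The tensor product of unipotent Jordan blocks of sizes $a$ and $b$ has $\min(a,b)$ blocks. Since $\gamma_1$ has at most two blocks, $\gamma_1\otimes\gamma_2$ has at most $18$. Its fixed space then has codimension at least $9$, contrary to Proposition 1.

So $G$ is almost simple. Its centre contains an element of order $3$, so it is of type $E_6$, or a quotient of $\mathrm{SL}_n$ with $3\mid n$. We examine the latter groups.

- The only irreducible representation of $\mathrm{SL}_3$ of dimension $27$ has highest weight $(2,2)$, and the centre acts trivially on it.
- The nontrivial irreducible representations of $\mathrm{SL}_6$ of dimension less than $35$ have dimension $6$, $15$, $20$ or $21$.
- For $n\ge9$, the nontrivial irreducible representations of $\mathrm{SL}_n$ other than the standard one and its dual have dimension at least $36$.

Thus $G$ is $\mathrm{SL}_{27}$ or $E_6$. The first stabilizes no line in $V^{\otimes 3}$, so Proposition 3 excludes it. $\square$

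Let $\rho_\lambda$ be the representation of the arithmetic fundamental group $\pi_1(U_{\mathbb Q})$ on $V(1)$. Its image normalizes $G$. The normalizer of $E_6$ in $\mathrm{GL}_{27}$ is $\mathbb G_m\cdot E_6$, because an outer automorphism exchanges the two representations of dimension $27$.

Let $\nu$ be the character by which $\pi_1(U_{\mathbb Q})$ acts on the line of $G$-invariants of $V(1)^{\otimes3}$. We have $\det\rho_\lambda=\nu^9$. The character $\nu$ is trivial on the geometric fundamental group, so it is a character of $G_{\mathbb Q}$.

We claim that $\nu^2=1$. The involution $\iota:(x,u,v)\mapsto(x,v,u)$ is defined over $\mathbb Q$, since it is induced by conjugation on $E^2$. It acts on $U$ and on $F$. It changes $h$ into $h^{-1}$, and therefore $L$ into $L^{-1}$. By Poincaré duality, $\iota^*V(1)$ is the dual of $V(1)$. Hence $\iota^*\nu=\nu^{-1}$. But $\iota^*\nu=\nu$, because $\nu$ comes from $G_{\mathbb Q}$. This proves the claim.

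It follows that $\rho_\lambda\otimes\nu$ acts on the invariant line by $\nu^4=1$. The subgroup of $\mathbb G_m\cdot E_6$ acting trivially on this line is $\mu_3\cdot E_6=E_6$. So $\rho_\lambda\otimes\nu$ takes its values in $E_6$, and its image is Zariski dense by Lemma 3.

For $f\in U(\mathbb Q)$, the cohomology of $L$ on $F_f$ is concentrated in degree $2$. By the trace formula, the characteristic polynomials of Frobenius at the good primes have coefficients in $E$ and do not depend on $\lambda$. In particular, $\nu=\det\rho_\lambda$ does not depend on $\lambda$, and the $\rho_{f,\lambda}$ form a compatible system.

Since $L$ has finite order, the Hodge decomposition and the Riemann–Roch theorem give
$$h^{2,0}=h^{0,2}=\chi(\mathcal O_{F_f})=6,\qquad h^{1,1}=27-12=15$$
for the fibres of $V$. This gives the Hodge–Tate weights.

Finally, the image of $\rho_\lambda\otimes\nu$ is a compact $\ell$-adic Lie group. By Serre's form of Hilbert's irreducibility theorem ([20], 10.6), it is also the image of $\rho_{f,\lambda}$ for all $f\in U(\mathbb Q)$ outside a thin set. This proves Theorem 1. $\square$

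## 3. Application to the inverse Galois problem.

The rigidity method realizes the simple groups $E_6(p)$ and ${}^2E_6(p)$ over $\mathbb Q$ for $p$ in certain classes modulo $19$ ([16], Chapter II).

**Corollary 2.** *Let $p$ be a sufficiently large prime. Let $\Gamma_p$ be the simple group $E_6(p)$ if $p\equiv1\bmod 3$, and the simple group ${}^2E_6(p)$ if $p\equiv2\bmod3$. Then $\Gamma_p$ and its triple cover $3.\Gamma_p$ are Galois groups of regular extensions of $\mathbb Q(t)$. In particular, they are Galois groups over $\mathbb Q$.*

*Proof.* Let $\tau$ generate $\mathbb Z/3$. Let $\Lambda$ be the kernel of $1+\tau+\tau^2$ on $H^2(Y_f(\mathbb C),\mathbb Z)$ modulo torsion. Over $E$, it is the sum of two eigenspaces, namely $V_f$ and its dual.

The automorphisms of $\Lambda_{\mathbb Q}$ which commute with $\tau$ and preserve the cup product form a unitary group. Over $E$, this group is $\mathrm{GL}(V_f)$. Let $\mathbf G$ be the Zariski closure in $\mathrm{GL}(\Lambda)$ of the image $\Gamma$ of $\pi_1(U(\mathbb C))$. By Lemma 3, $\mathbf G_{\mathbb Q}$ is a simply connected group of type $E_6$. The same holds for $\mathbf G_{\mathbb F_p}$ for large $p$.

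Frobenius fixes the two eigenspaces of $\tau$ if $p\equiv1\bmod 3$, and exchanges them if $p\equiv2\bmod3$. So $\mathbf G_{\mathbb F_p}$ is split in the first case and an outer form in the second. In both cases, $\mathbf G(\mathbb F_p)=3.\Gamma_p$.

By strong approximation [17], a finitely generated Zariski dense subgroup of a simply connected, absolutely almost simple $\mathbb Q$-group maps onto its group of $\mathbb F_p$-points for almost all $p$. So $\Gamma\to\mathbf G(\mathbb F_p)$ is onto for large $p$.

The group $\pi_1(U_{\mathbb Q})$ acts on $\Lambda\otimes\mathbb Z_p(1)\otimes\nu$. It commutes with $\tau$ and preserves the cup product. By 2.5, it acts through $\mathbf G(\mathbb Z_p)$. The arithmetic and geometric fundamental groups therefore have the same image $\mathbf G(\mathbb F_p)$ modulo $p$.

We obtain a geometrically connected Galois cover of $U$ over $\mathbb Q$ with group $3.\Gamma_p$. By Bertini's theorem, it stays geometrically connected over a general line defined over $\mathbb Q$. Its quotient by the centre has group $\Gamma_p$. Hilbert's irreducibility theorem gives the last assertion. $\square$

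## 4. Geometric representations with monodromy group $\mathrm{GL}_n$.

Van Geemen and Top constructed motivic representations of $G_{\mathbb Q}$ of dimension $3$ which are not self-dual [22]. Katz obtained open image in $\mathrm{GL}_n(\mathbb Q_\ell)$ for even $n\geq6$, when $\ell\equiv1$ modulo $3$ or $4$ [12]. The torus $S$ also gives the odd dimensions.

**Proposition 4.** *Let $n\ge4$ and let $\lambda$ be a finite place of $E$. There is a representation $G_{\mathbb Q}\to\mathrm{GL}_n(E_\lambda)$ with Zariski dense image which occurs in the $H^2$ of a smooth projective surface over $\mathbb Q$. If $\ell\equiv1\bmod3$, its image is open in $\mathrm{GL}_n(\mathbb Q_\ell)$.*

*Proof.* Consider the two elliptic curves over $\mathbb Q(t)$
$$y^2=z(z^2+tz+1),\qquad y^2=z^3+tz^2+1.$$
The first has fibres $I_1$ at $t=\pm2$ and $I_4^*$ at infinity. The second has three fibres $I_1$, and $I_3^*$ at infinity. Their conductors have degrees $4$ and $5$.

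A quadratic twist by a squarefree polynomial of even degree preserves the type at infinity. A root at a multiplicative fibre adds $1$ to the degree of the conductor, and any other root adds $2$. Twists of the first curve thus give the degrees $4+4k$, $6+4k$ and $7+4k$, for $k\geq0$. Twists of the second give $5+4k$.

Choose such a curve with conductor of degree $n$, and let $\mathcal E$ be its rank two local system. For $a\in \operatorname{Res}_{E/\mathbb Q}\mathbb A^1$ with conjugate $b$, the function $(t-a)/(t-b)$ takes its values in $S$. As in 2.1.3, it defines a $\mathbb Z/3$-cover of $\mathbb P^1$ over $\mathbb Q$, and a local system $L_{a,b}$. Let $j$ be the inclusion of the open set where $\mathcal E\otimes L_{a,b}$ is lisse, and put
$$\mathcal W_{a,b}=H^1\big(\mathbb P^1,\ j_*(\mathcal E\otimes L_{a,b})\big).$$

These spaces form a lisse sheaf, pure of weight $2$, on a dense open subset of $\mathbb A^2_{\mathbb Q}$. Its rank is $n$ by the Euler characteristic formula. Its fibres occur in the $H^2$ of the elliptic surface pulled back to the cover. We show that its geometric monodromy group contains $\mathrm{SL}_n$.

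Over $\mathbb C$, the variables $a$ and $b$ are independent. Fix a general $b$ and move it to infinity. As a function of $a$, and up to a twist of rank one, $\mathcal W$ is the middle convolution $\mathcal M$ of $\mathcal E$ with a Kummer sheaf of order $3$.

Katz's theory ([10], 2.9 and 3.3) gives two facts. First, $\mathcal M$ is irreducible, because $\mathcal E$ is. Second, at each bad point of $\mathcal E$, the local monodromy of $\mathcal M$ modulo its invariants is that of $\mathcal E$ modulo its invariants, multiplied by a fixed primitive cube root of unity $\zeta$. The monodromy group $H$ of $\mathcal M$ is thus generated by elements of two kinds.

- At a fibre $I_1$, the eigenvalues are $1$ with multiplicity $n-1$, and $\zeta$.
- At a fibre $I_k^*$, the eigenvalues are $1$ with multiplicity $n-2$, and $-\zeta$ twice. If $k>0$, the sixth power of this element is a transvection.

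So the identity component $H^0$ contains a transvection. It acts nontrivially on just one irreducible summand for $H^0$, which therefore has multiplicity one. By Clifford's theorem, all the isotypic components for $H^0$ are irreducible, and $H$ permutes them transitively.

An element which permutes $r>1$ of these components cyclically has a coset of $\mu_r$ among its eigenvalues. None of the generators has this property. Hence $H^0$ is irreducible.

A connected semisimple irreducible group containing a transvection is $\mathrm{SL}_n$ or $\mathrm{Sp}_n$ ([9], Chapter 1). Suppose that the derived group of $H^0$ is $\mathrm{Sp}_n$. Then $H\subset\mathrm{GSp}_n$, so the eigenvalues of each generator, with their multiplicities, are stable under some map $\alpha\mapsto c/\alpha$. A generator of the second kind forces $n=4$. But for $n=4$ there is also a generator of the first kind, which has no such symmetry. So $H\supset\mathrm{SL}_n$.

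The determinant of $\mathcal W$ has infinite order, since the weight is $2$. The arithmetic monodromy group is therefore $\mathrm{GL}_n$, and we specialize as in 2.5. If $E_\lambda=\mathbb Q_\ell$, the Lie algebra of the image is a noncentral ideal of $\mathfrak{gl}_n$ on which the trace is nonzero. It is then all of $\mathfrak{gl}_n$, and the image is open. $\square$

*Remark.* The representations of Theorem 1 and Proposition 4 are not isomorphic to a twist of their dual on any open subgroup of $G_{\mathbb Q}$. The conjectures of Fontaine–Mazur [8] and Langlands predict that they come from cuspidal automorphic representations over $\mathbb Q$. We do not prove this.
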